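\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\newtheorem{ques}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\PG}{\mathcal{P}}
\DeclareMathOperator{\lk}{lk}

\title{Goeritz groups need not be finitely generated}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By passing between knotoids and their double branched covers, we prove that the Goeritz group of the $4$-bridge sphere of the unknot is not finitely generated. Equivalently, the hyperelliptic Goeritz group of the genus $3$ Heegaard splitting of $S^3$ is not finitely generated, so the equivariant version of Powell's conjecture fails. Moreover, in every genus $g\geq 4$ we construct a Heegaard splitting of a closed hyperbolic $3$-manifold whose Goeritz group is not finitely generated.
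\end{abstract}

\maketitle

\section{Introduction}

The \emph{Goeritz group} of a Heegaard splitting $V\cup_\Sigma W$ consists of the mapping classes of $\Sigma$ that extend over both handlebodies. Goeritz \cite{goeritz} found finitely many generators for the genus $2$ splitting of $S^3$, and this group is in fact finitely presented (see \cite{scharlemann}, \cite{akbas}, \cite{cho}). Powell's conjecture \cite{powell} proposes a finite generating set for the splitting of $S^3$ of any genus. Freedman and Scharlemann \cite{FS} confirmed it in genus $3$.

For general splittings, Minsky asked when the Goeritz group is finite, or finitely generated (see \cite{gordon}). It is finite if the Hempel distance is large (\cite{namazi}, \cite{johnson}), and Iguchi \cite{iguchi} gave a geometric criterion for finite generation. To our knowledge, no splitting was known for which finite generation fails.

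Hirose, Iguchi, Kin and Koda \cite{HIKK} introduced the corresponding group for a bridge sphere of a link. It is again finite when the distance is large \cite{IK}. The basic case is the Goeritz group $\G_n$ of the $n$-bridge sphere of the unknot. It is shown in \cite{HIKK} that $\G_3$ is finitely presented, and the problem of whether finite generation persists for $n\geq4$ is left open there. Our main result, proved in Section \ref{sec:main}, is that it does not.

\begin{thm}\label{thm:main}
The group $\G_4$ is not finitely generated. More precisely, its finite-index subgroup $\PG$ of elements fixing each of the eight marked points has infinite-dimensional $H_1(\PG;\Q)$.
\end{thm}

In the double cover of $S^3$ branched along the unknot, the $n$-bridge sphere lifts to the Heegaard surface of genus $n-1$. The centraliser of the covering involution $\tau$ in the Goeritz group of this surface is called the \emph{hyperelliptic Goeritz group}. Its quotient by $\langle\tau\rangle$ is isomorphic to $\G_n$ \cite{HIKK}. Hence Theorem \ref{thm:main} has the following consequence.

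\begin{cor}\label{cor:hyp}
The hyperelliptic Goeritz group of the genus $3$ Heegaard splitting of $S^3$ is not finitely generated.
\end{cor}

Thus the theorem of Freedman and Scharlemann has no equivariant counterpart, whichever finite list of symmetric moves one allows.

The idea behind Theorem \ref{thm:main} comes from the correspondence of Barbensi, Buck, Harrington and Lackenby \cite{BBHL} between knotoids and strongly invertible knots. A compressing disc for the $3$-bridge sphere of the unknot determines a knotoid, which can be recognised from its lift. We show that when the lift is knotted, the disc has only one disjoint partner on the other side of the $4$-bridge sphere. Dragging the partner around the disc gives an element of $\G_4$. The elements obtained from different torus knots turn out to be independent in homology, up to finitely many relations.

Elements of the same kind also settle the problem for Heegaard splittings. Here branched covers are not needed.

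\begin{thm}\label{thm:closed}
For every $g\geq4$ there is a closed orientable hyperbolic $3$-manifold with a genus $g$ Heegaard splitting whose Goeritz group is not finitely generated. In fact, a finite-index subgroup maps onto a free group of infinite rank.
\end{thm}

Neither theorem decides Powell's conjecture itself, or the finite generation of $\G_n$ for $n\geq5$.

\subsection*{Structure of the paper}
Section \ref{sec:prelim} collects what we need about bridge spheres, disc complexes and eyeglass twists. In Section \ref{sec:dbc} we use double branched covers to find infinitely many inequivalent configurations of discs with a unique partner. In Section \ref{sec:homology} we prove a finiteness property of the disc complex. These ingredients are combined in Section \ref{sec:main} to prove Theorem \ref{thm:main}. Theorem \ref{thm:closed} is proved in Section \ref{sec:closed}.

All mapping classes preserve orientation. Our notation is as follows:
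\begin{itemize}
\item $U$ is the unknot, and $T_{p,q}$ is the $(p,q)$-torus knot;
\item $S$ is a bridge sphere for $U$, with sides $V$ and $W$, and $P=S\cap U$;
\item $\pi\colon S^3\to S^3$ is the double cover branched along $U$, with covering involution $\tau$;
\item $T_c$ is the Dehn twist about a curve $c$;
\item $\lk(\sigma)$ is the link of a simplex $\sigma$, and $\lk(\varnothing)$ is the whole complex.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}

An \emph{$n$-bridge sphere} for $U$ is a sphere $S$, transverse to $U$, that cuts $(S^3,U)$ into two trivial $n$-string tangles $V$ and $W$. By Otal \cite{otal}, it is unique up to a homeomorphism of $(S^3,U)$ respecting the sides. The Goeritz group $\G_n$ is the group of mapping classes of $(S,P)$ that extend over both tangles.

A \emph{system of shadows} for $V$ is a union of $n$ disjoint arcs in $S$ that cobound disjoint discs with the strands of $V$. A homeomorphism of $(S,P)$ taking one such system to another extends over the tangle $V$.

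\subsection{The disc complex}
By a \emph{curve} we mean a simple closed curve in $S\setminus P$ with at least two points of $P$ on each side, usually taken up to isotopy. Two disjoint curves that induce the same partition of $P$ are isotopic.

A \emph{$V$-curve} is a curve that bounds a disc in $V\setminus U$, and \emph{$W$-curves} are defined in the same way. The disc of a $V$-curve cuts $V$ into two trivial tangles. In particular, a $V$-curve never separates the two ends of a strand of $V$. Since $U$ is connected, no curve is both a $V$-curve and a $W$-curve. We call a $V$-curve or $W$-curve \emph{small} if it encloses exactly two points of $P$. When $n=4$ the others have four points on each side, and we call them \emph{large}.

\begin{defi}
The \emph{disc complex} $\Gamma$ has the $V$-curves and the $W$-curves as its vertices. A set of vertices spans a simplex if they are pairwise disjoint. The full subcomplexes on the $V$-curves and on the $W$-curves are denoted by $\Gamma_V$ and $\Gamma_W$.
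\end{defi}

We use the following criterion.

\begin{thm}[Theorem 4.2 in \cite{cho}]\label{thm:cho}
Let $L$ be a non-empty full subcomplex of the disc complex of a handlebody of genus at least $2$. Suppose that whenever two discs of $L$ intersect and are in minimal position, surgery on one along an outermost subdisc of the other produces at least one disc of $L$. Then $L$ is contractible.
\end{thm}

\begin{lemma}\label{lem:contractible}
Let $\sigma$ be a possibly empty simplex of $\Gamma$ containing at most one $V$-curve. Then $\lk(\sigma)\cap\Gamma_V$ is empty or contractible. The same holds with $V$ and $W$ exchanged.
\end{lemma}

\begin{proof}
The exterior of the strands in $V$ is a handlebody, and $\lk(\sigma)\cap\Gamma_V$ is a full subcomplex of its disc complex. Put two intersecting vertices $u,v$ in minimal position, away from $\sigma$. Surgery on the disc of $u$ gives two discs. Their boundaries $u_1,u_2$ lie in $S\setminus P$, miss $\sigma$, and cobound a pair of pants with $u$.

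By minimality neither $u_i$ bounds an unmarked disc, and by linking number neither bounds a once-marked disc. So both are $V$-curves. They are not isotopic, because otherwise the pair of pants would lie in the unmarked annulus between them and $u$ would be trivial. Hence one of them is not a vertex of $\sigma$, and Theorem \ref{thm:cho} applies.
\end{proof}

\subsection{Eyeglass twists}\label{sec:eyeglass}
The following elements were introduced in \cite{FS} for Heegaard surfaces, and the same definition works for bridge spheres. Let $a$ be a $V$-curve and $b$ a $W$-curve disjoint from it. Join them by an embedded arc. A neighbourhood of the union is a pair of pants, with boundary curves $a$, $b$ and $e$, say. The \emph{eyeglass twist} along the arc is
$$\eta=T_e\,T_a^{-1}\,T_b^{-1}.$$

The twist $T_a$ extends over $V$ as a twist along a disc. Capping the pair of pants with this disc gives an annulus in $V$, disjoint from $U$, with boundary $e\cup b$. Twisting along the annulus extends $T_eT_b^{-1}$. So $\eta$ extends over $V$, and by symmetry over $W$. It therefore lies in the Goeritz group, and it fixes every marked point.

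\section{Double branched covers}\label{sec:dbc}

\subsection{Discs and knotoids}
Let $n\geq3$ and let $a$ be a small $V$-curve. Its disc cuts off from $V$ a ball $B_a$ containing one strand. Define
$$M(a)=\pi^{-1}(W\cup B_a).$$
This manifold is the handlebody $\pi^{-1}(W)$ with one $2$-handle attached. Its homeomorphism type depends only on the $\G_n$-orbit of $a$.

When $n=3$, the rest of $V$ is a trivial $2$-string tangle. It is thus a regular neighbourhood of an arc $t$ with both ends on $U$. The graph $U\cup t$ is a $\theta$-curve with a preferred unknotted cycle, and so it defines a knotoid \cite{turaev}. By \cite[Theorem 1.1]{BBHL}, the strongly invertible knot $(\pi^{-1}(t),\tau)$ determines this knotoid up to reversion and rotation. The manifold $M(a)$ is the exterior of that knot. We now use the correspondence in the opposite direction: we choose the knots first, and obtain the curves as quotients.

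\subsection{An example: torus knotoids}
The discs in the next proof are the middle tunnels of torus knots, see \emph{e.g.} \cite{CM}.

\begin{lemma}\label{lem:torus}
For every $k\geq1$, the $3$-bridge sphere of $U$ contains disjoint small $V$-curves $a_k$ and $a_k'$ such that $M(a_k)$ and $M(a'_k)$ are the exteriors of $T_{2,2k+1}$ and $T_{3,3k+1}$.
\end{lemma}

\begin{proof}
Let $F_0$ be a Heegaard torus of $S^3$ with an open disc removed. The complement of $F_0\times I$ is a handlebody. By Waldhausen's uniqueness theorem \cite{waldhausen} we may therefore identify $\pi^{-1}(V)$ with $F_0\times I$.

Since $3(2k+1)-2(3k+1)=1$, there are disjoint essential arcs in $F_0$ of slopes $(2,2k+1)$ and $(3,3k+1)$. Their products with $I$ are disjoint, non-parallel, non-separating discs. Cutting $F_0\times I$ along either disc leaves a neighbourhood of the corresponding torus knot.

Give the genus $2$ surface $\pi^{-1}(S)$ a $\tau$-invariant hyperbolic metric, and make the boundaries of the two discs geodesic. Each is then $\tau$-invariant and contains two fixed points \cite{HS}. So they project to disjoint arcs with ends in $P$. Let $a_k$ and $a'_k$ be the boundaries of thin neighbourhoods of these arcs.

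The preimage of $a_k$ consists of two parallel copies of the first geodesic, exchanged by $\tau$. By the equivariant Dehn lemma \cite{MY1}, they bound disjoint discs in $\pi^{-1}(V)$ that are exchanged by $\tau$. These miss the fixed set, so they project to a disc in $V\setminus U$ with boundary $a_k$. The ball between them is $\pi^{-1}(B_{a_k})$. Hence $M(a_k)$ is the exterior of $T_{2,2k+1}$. The same argument applies to $a'_k$.
\end{proof}

\subsection{Discs with a unique partner}
From here to the end of Section \ref{sec:main}, $S$ is the $4$-bridge sphere.

\begin{lemma}\label{lem:partner}
Let $a$ be a small $V$-curve such that $\pi_1(M(a))$ is not free. Then at most one $W$-curve is disjoint from $a$.
\end{lemma}

\begin{proof}
Suppose there are at least two. By Lemma \ref{lem:contractible} the complex $\lk(a)\cap\Gamma_W$ is connected, so it has an edge. If both ends of this edge are small, their band sum along an arc missing $a$ is large. In any case, some large $W$-curve is disjoint from $a$.

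Its disc cuts $W$ into two trivial $2$-string tangles $W_1$ and $W_2$, with $a\subset\partial W_1$. The ball $W_1\cup B_a$ has just two points of $U$ on its boundary. As $U$ is the unknot, this ball meets $U$ in an unknotted arc, and its preimage is a ball. The preimage of $W_2$ is a solid torus. Now $M(a)$ is obtained by gluing these two preimages along two discs. So it is a handlebody, which is a contradiction.
\end{proof}

\begin{defi}
A \emph{knotted triple} is a simplex $\{a,a',b\}$ of $\Gamma$ in which $a,a'$ are small $V$-curves, $b$ is a small $W$-curve, and neither $\pi_1(M(a))$ nor $\pi_1(M(a'))$ is free.
\end{defi}

By Lemma \ref{lem:partner}, $b$ is then the only $W$-curve disjoint from $a$, and the only one disjoint from $a'$.

\begin{prop}\label{prop:triples}
There are infinitely many $\G_4$-orbits of knotted triples.
\end{prop}

\begin{proof}
Start from the curves $a_k,a'_k$ of Lemma \ref{lem:torus}. Perturb $U$ in a small ball around a marked point enclosed by neither, so that it acquires one new short strand on each side of the sphere. This gives the $4$-bridge sphere, on which $a_k$ and $a'_k$ are still small $V$-curves. Let $b_k$ be the small $W$-curve around the new strand of $W$. It is disjoint from both.

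The tangle $W\cup B_{a_k}$ has gained one boundary-parallel strand, split off by a disc. So $M(a_k)$ has gained a $1$-handle, and likewise $M(a'_k)$. Their fundamental groups are now
$$\pi_1(S^3\setminus T_{2,2k+1})*\Z\qquad\text{and}\qquad\pi_1(S^3\setminus T_{3,3k+1})*\Z.$$
Neither is free, so $\{a_k,a'_k,b_k\}$ is a knotted triple. By uniqueness of free product decompositions, this unordered pair of groups determines the two torus knot groups, and hence $k$.
\end{proof}

\section{Spanning discs and the disc complex}\label{sec:homology}

The aim of this section is the following finiteness statement. It will limit the relations between the elements of $\G_4$ attached to different knotted triples.

\begin{prop}\label{prop:homology}
We have $H_1(\Gamma)=0$, and $H_2(\Gamma)$ is finitely generated as a $\Z[\G_4]$-module.
\end{prop}

Lee \cite{lee} showed that the disc complexes of these bridge spheres are not contractible. To control their homology we adapt Bachman's method \cite{bachman1} of turning a cycle in a disc complex into a family of isotopies. The surface that we move is a spanning disc for $U$.

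\subsection{A single spanning disc}
Call an embedded disc $D$ with $\partial D=U$ \emph{admissible} if, near each point of tangency, $S$ and $D$ have the form $\{z=0\}$ and $\{z=u^2\pm w^{m+1}\}$ for some $m\geq1$, and the integers $m$ add up to at most $3$.

In that case $Z=D\cap S$ is a graph, possibly with isolated points and circle components. Its leaves are the eight points of $P$. It has at most three other vertices, all of valence $4$. If it has three, they are non-degenerate saddles and there are no other tangencies. We call $D$ \emph{exceptional} if all of $P$ lies in one component of $Z$.

\begin{lemma}\label{lem:cone}
Let $D$ be admissible and not exceptional, and let $R$ be a regular neighbourhood of $Z$ in $S$. Then some component $c$ of $\partial R$ is a vertex of $\Gamma$. Every vertex of $\Gamma$ with a representative disjoint from $D$ is equal or adjacent to $c$.
\end{lemma}

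\begin{proof}
Choose a regular neighbourhood $N$ of $D$ in $S^3$ with $N\cap S=R$. The sphere $\partial N$ misses $U$ and meets $S$ in $\partial R$. Each component of $\partial R$ therefore has linking number zero with $U$, and has an even number of points of $P$ on each side.

Since $P$ meets at least two components of $R$, some component of $\partial R$ separates $P$. Among these, let $c$ be innermost on $\partial N$. Consider the piece of $\partial N\setminus S$ adjacent to $c$ on its inner side. It is a planar surface in $V$ or in $W$, and its other boundary components bound unmarked discs in $S$. So $c$ is null-homotopic in $V\setminus U$ or in $W\setminus U$. By Dehn's lemma it is a vertex of $\Gamma$. Finally, any curve disjoint from $Z$ can be isotoped off $R$.
\end{proof}

Now suppose that $D$ is exceptional. A connected graph with eight leaves and $j$ vertices of valence $4$ has Euler characteristic $4-j$. So the component $\Theta$ of $Z$ containing $P$ is a tree with three saddles. We call $\Theta$ an \emph{exceptional tree}. The other components of $Z$ are circles of transverse intersection. They lie in the open disc $S\setminus\Theta$, so they bound unmarked discs.

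\begin{lemma}\label{lem:trees}
There are finitely many $\G_4$-orbits of isotopy classes of exceptional trees.
\end{lemma}

\begin{proof}
Innermost disc exchanges remove the circles, giving a spanning disc that meets $S$ exactly in $\Theta$. The tree cuts this disc into eight subdiscs, one for each strand of $V$ and $W$. At each saddle, two opposite corners belong to subdiscs in $V$, and the other two to subdiscs in $W$. Record this choice at each vertex of $\Theta$.

Smoothing all three vertices along the $V$-corners gives a system of shadows for $V$. Smoothing them the other way gives one for $W$. Hence an orientation-preserving homeomorphism of $S$ that takes one decorated exceptional tree to another represents an element of $\G_4$. Up to such homeomorphisms, there are only finitely many decorated trees of this size in a sphere.
\end{proof}

For an exceptional tree $\Theta$, consider the graphs obtained by smoothing some of its vertices, each in either way. Let $\Gamma(\Theta)$ be the full subcomplex of $\Gamma$ on those vertices that occur in the boundaries of regular neighbourhoods of these graphs. It is a finite complex.

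\subsection{Families of spanning discs}

\begin{proof}[Proof of Proposition \ref{prop:homology}]
Let $i\in\{1,2\}$. Represent a class in $H_i(\Gamma)$ by a simplicial map $f\colon Y\to\Gamma$, where $Y$ is a closed oriented $i$-manifold. Choose a compact oriented $(i+1)$-manifold $B$ with $\partial B=Y$, and a metric on $B$. For $y\in Y$, let $\lambda_v(y)$ be the barycentric coordinate of $f(y)$ at the vertex $v$. The largest of these is at least $1/3$.

We first construct a family of spanning discs over $B$. For each of the finitely many vertices $v$ in the image of $f$, choose a disc $\Delta_v$ in $V\setminus U$ or $W\setminus U$ with boundary $v$, so that adjacent vertices have disjoint discs. For instance, take geodesic boundaries and then discs of least area \cite{MY2}. Thicken the $\Delta_v$ to balls $N_v\subset S^3\setminus U$, again disjoint for adjacent vertices.

Fix a spanning disc $D$. Since $\Delta_v$ can be shrunk inside $N_v$ towards a point off $D$, there is an isotopy $\phi_v^t$, $t\in[0,1]$, starting at the identity and supported in $N_v$, with $\phi_v^1(D)\cap\Delta_v=\varnothing$. Put $t_v=\min(1,4\lambda_v)$ on $Y$, and extend $t_v$ over $B$ by damping it to zero along a collar. At each $y\in B$, the vertices with $t_v(y)>0$ span a simplex, so the corresponding isotopies have disjoint supports. We may therefore define
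$$D_y=\Big(\prod_v\phi_v^{t_v(y)}\Big)(D).$$
By construction,
\begin{equation}\label{eq:miss}
D_y\cap\Delta_v=\varnothing\quad\text{whenever $y\in Y$ and $\lambda_v(y)\geq1/4$.}
\end{equation}

This property survives small perturbations of the family. A tangency of type $u^2\pm w^{m+1}$ has codimension $m$, and all other tangencies have codimension at least $4$. By multijet transversality, after a perturbation supported away from $U$ every $D_y$ is admissible. Moreover, three simultaneous saddles do not occur if $i=1$. If $i=2$, they occur only at finitely many points, all in the interior of $B$.

Let $y_1,\dots,y_l$ be the points at which $D_y$ is exceptional, with trees $\Theta_1,\dots,\Theta_l$. For every other $y$, choose a curve $c_y$ as in Lemma \ref{lem:cone}. If $y$ is close to $y_j$, then $D_y\cap S$ is isotopic to a partial smoothing of $\Theta_j$ together with trivial circles, and so $c_y\in\Gamma(\Theta_j)$. Remove from $B$ an open ball around each $y_j$, small enough that this holds on its boundary sphere $Y_j$. Call the result $B'$.

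We next assemble the curves $c_y$ into a map $B'\to\Gamma$. For each $y\in B'$ choose an open ball $O_y$ with centre $y$ and radius $r(y)$ so small that:
\begin{enumerate}
\item $c_y$ misses $D_{y'}$ whenever $d(y,y')<2r(y)$;
\item $O_y$ meets no component of $\partial B'$ that does not contain $y$;
\item if $y\in Y$ and $\lambda_v(y)<1/4$, then $\lambda_v<1/4$ on $O_y\cap Y$.
\end{enumerate}
Pass to a finite subcover. Suppose that $O_y$ meets $O_{y'}$, with $r(y)\geq r(y')$. By (1) the curve $c_y$ misses $D_{y'}$, so by Lemma \ref{lem:cone} it is equal or adjacent to $c_{y'}$. As $\Gamma$ is a flag complex, a partition of unity $(\mu_y)$ subordinate to the subcover defines a map
$$\Phi=\sum_y\mu_y\,c_y\colon B'\longrightarrow\Gamma.$$
By (2), $\Phi(Y_j)\subset\Gamma(\Theta_j)$.

It remains to compare $\Phi|_Y$ with $f$. The map $f$ is homotopic to the map $f'$ whose barycentric coordinates are proportional to $\max(\lambda_v-1/4,0)$. Let $y'\in Y$, let $v$ be a vertex in the support of $f'(y')$, and let $c_y$ be a vertex with $\mu_y(y')>0$. By (2) and (3) we have $y\in Y$ and $\lambda_v(y)\geq1/4$. So $v$ misses $D_y$ by \eqref{eq:miss}, and it is equal or adjacent to $c_y$. Thus $f'(y')$ and $\Phi(y')$ always lie in a common simplex, and $f'$ is homotopic to $\Phi|_Y$.

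It follows that $f_*[Y]$ is a sum of classes supported in the complexes $\Gamma(\Theta_j)$. For $i=1$ there are no such complexes, so $H_1(\Gamma)=0$. For $i=2$ they are finite, and by Lemma \ref{lem:trees} they fall into finitely many $\G_4$-orbits, independently of $f$. This proves the proposition.
\end{proof}

\section{The Goeritz group of the unknot}\label{sec:main}

\subsection{The stabiliser of a knotted triple}
Recall that $\PG\leq\G_4$ is the subgroup fixing $P$ pointwise. We write $\PG_\sigma$ for the stabiliser in $\PG$ of a simplex $\sigma$. It fixes each vertex of $\sigma$, because distinct vertices of $\sigma$ induce distinct partitions of $P$.

\begin{lemma}\label{lem:local}
Let $\sigma=\{a,a',b\}$ be a knotted triple.
\begin{enumerate}
\item Every vertex $s$ of $\lk(\sigma)$ is a large $V$-curve that separates the four points enclosed by $a$ and $a'$ from the other four. In particular, $\lk(\sigma)$ has no edges.
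\item There is a surjective homomorphism $\varphi_\sigma\colon\PG_\sigma\to\Z$ that vanishes on $\PG_{\sigma\cup\{s\}}$ for every vertex $s$ of $\lk(\sigma)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:partner}, $s$ is a $V$-curve. The two points enclosed by $b$ are the ends of a strand of $W$. As $U$ is connected, they lie on different strands of $V$, and these are the two strands not enclosed by $a$ or $a'$. The curve $s$ separates neither the two points enclosed by $b$, nor the ends of a strand of $V$. So all four ends of these two strands lie on one side of $s$. Since $s$ is distinct from $a$ and $a'$, the other four points of $P$ all lie on the opposite side. This proves (1).

The part of $S$ outside $a$, $a'$ and $b$ is a pair of pants with two marked points $x,x'$. Collapse its three boundary curves to marked points, and forget $x'$. This gives a sphere with four marked points $a,a',b,x$, and a homomorphism from $\PG_\sigma$ to its pure mapping class group. That group has the presentation
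$$\langle\, T_{aa'},T_{ab},T_{ax}\mid T_{aa'}T_{ab}T_{ax}=1\,\rangle,$$
where each generator is the twist about a curve enclosing the two points indicated. Twists about curves inducing the same partition are conjugate, and the stabiliser of a curve is generated by its twist. Define $\varphi_\sigma$ by composing with
$$T_{aa'}\mapsto0,\qquad T_{ab}\mapsto1,\qquad T_{ax}\mapsto-1.$$

By (1), each $s$ becomes a curve separating $\{a,a'\}$ from $\{b,x\}$. So $\varphi_\sigma$ vanishes on $\PG_{\sigma\cup\{s\}}$. On the other hand, take an eyeglass twist along an arc from $a$ to $b$ that misses $a'$. It lies in $\PG_\sigma$, and $\varphi_\sigma$ sends it to $1$.
\end{proof}

\subsection{Proof of the main theorem}
In this subsection homology has coefficients in $\Q$. For a space $A$ with an action of $\PG$, we write $H^{\PG}_*(A)$ for the homology of the Borel construction $E\PG\times_{\PG}A$. If every component of $A$ is open and contractible, then $H_1^{\PG}(A)$ is the direct sum of the groups $H_1$ of the stabilisers, with one summand for each orbit of components.

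\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $X$ be the preimage of $1/2$ under the simplicial map $\Gamma\to[0,1]$ that sends $\Gamma_V$ to $0$ and $\Gamma_W$ to $1$. It has one cell $\alpha\times\beta$ for each pair of non-empty simplices $\alpha\subset\Gamma_V$ and $\beta\subset\Gamma_W$ that together span a simplex. Both $\Gamma_V$ and $\Gamma_W$ are contractible, by Lemma \ref{lem:contractible}. So the Mayer--Vietoris sequence gives equivariant isomorphisms
$$\widetilde H_i(X)\cong H_{i+1}(\Gamma),\qquad i\geq0.$$
By Proposition \ref{prop:homology}, $X$ is connected and $H_1(X)$ is a finitely generated module over $\G_4$, hence also over $\PG$. Consider the exact sequence
$$H_1(X)_{\PG}\longrightarrow H_1^{\PG}(X)\longrightarrow H_1(\PG)\longrightarrow0.$$
The space of coinvariants on the left is finite-dimensional. It therefore suffices to show that $H_1^{\PG}(X)$ is infinite-dimensional.

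Each knotted triple $\sigma=\{a,a',b\}$ gives an open edge $e_\sigma$ of $X$, with ends $(a,b)$ and $(a',b)$. The link in $X$ of the vertex $(a,b)$ is $\lk(\{a,b\})$. By Lemma \ref{lem:partner} this link lies in $\Gamma_V$, and it contains $a'$. So it is contractible, by Lemma \ref{lem:contractible}. The same holds for $(a',b)$. Let $X'$ be obtained from $X$ by deleting the ends of all the edges $e_\sigma$. Since the deleted points have contractible links, the inclusion $X'\to X$ is a homology equivalence, and
$$H_1^{\PG}(X')\cong H_1^{\PG}(X).$$

We cover $X'$ by two invariant open sets. Let $A$ be the complement in $X'$ of the edges $e_\sigma$, and let $C$ be the union of their open stars. By Lemma \ref{lem:local}(1), the open star of $e_\sigma$ consists of $e_\sigma$ and one open triangle $\{a,a',s\}\times\{b\}$ for each vertex $s$ of $\lk(\sigma)$. As $s$ is large, such a triangle belongs to only one of these stars. Thus $C$ is a disjoint union of contractible sets, one for each knotted triple, and $A\cap C$ is a disjoint union of open triangles. The Mayer--Vietoris sequence reads
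$$\bigoplus_{(\sigma,s)}H_1(\PG_{\sigma\cup\{s\}})\xrightarrow{\ j\ }H_1^{\PG}(A)\oplus\bigoplus_{\sigma}H_1(\PG_\sigma)\longrightarrow H_1^{\PG}(X'),$$
where the sums run over representatives of the $\PG$-orbits.

Map the middle term to $\bigoplus_\sigma\Q$, by zero on $H_1^{\PG}(A)$ and by $\varphi_\sigma$ on $H_1(\PG_\sigma)$. By Lemma \ref{lem:local}(2) this map is surjective and vanishes on the image of $j$. By Proposition \ref{prop:triples} its target is infinite-dimensional. Hence the cokernel of $j$ is infinite-dimensional. This cokernel embeds in $H_1^{\PG}(X')$, so $H_1(\PG)$ is infinite-dimensional.

In particular $\PG$ is not finitely generated. Since it has finite index in $\G_4$, neither is $\G_4$.
\end{proof}

\begin{rmk}
There is no conflict with \cite{FS}. In the genus $3$ handlebody $\pi^{-1}(V)$, many discs that are not symmetric are disjoint from the lift of a knotted triple. The analogue of Lemma \ref{lem:local}(1) is then false.
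\end{rmk}

The proof of Lemma \ref{lem:local}(1) also depends on there being exactly four bridges. This leaves the following.

\begin{ques}
Is $\G_n$ finitely generated for some $n\geq5$?
\end{ques}

\section{Heegaard splittings of hyperbolic manifolds}\label{sec:closed}

We now prove Theorem \ref{thm:closed}. In this section $V\cup_\Sigma W$ is a Heegaard splitting, and a $V$-curve is an essential curve on $\Sigma$ bounding a disc in $V$. We will arrange that there is essentially one disjoint pair of a $V$-curve and a $W$-curve, so that the whole Goeritz group preserves it.

\subsection{Barrier surfaces}
The surface $\Sigma$ is called \emph{critical} if its $V$-curves and $W$-curves can be partitioned into two sets $\mathcal C_0$ and $\mathcal C_1$ with the following properties. Each set contains a disjoint pair consisting of a $V$-curve and a $W$-curve, and no such pair has one member in each set. We need this special case of a theorem of Bachman.

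\begin{thm}[\cite{bachman2}]\label{thm:barrier}
Let $M_1$ and $M_2$ be compact orientable hyperbolic $3$-manifolds with connected, totally geodesic, homeomorphic boundaries, and fix $g$. Glue them by a fixed homeomorphism composed with a sufficiently high power of a pseudo-Anosov map. Then every closed critical surface of genus at most $g$ in the resulting manifold can be isotoped off the gluing surface.
\end{thm}

\subsection{The construction}
Fix $g\geq4$. By \cite{FMP}, there is a compact orientable hyperbolic $3$-manifold with connected totally geodesic boundary of genus $g-2$ and with Heegaard genus $g-1$. It contains a properly embedded arc whose exterior is a handlebody. Take two copies $M_1,M_2$, with arcs $t_1,t_2$. Glue them as in Theorem \ref{thm:barrier}, keeping the four endpoints distinct. Call the result $M$, and the gluing surface $F$. The manifold $M$ is Haken and atoroidal, and hence hyperbolic.

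We will use two facts about $M_i$. Since $F$ is totally geodesic in $M_i$, the group $\pi_1(F)$ is a proper malnormal subgroup of $\pi_1(M_i)$. Since $\pi_1(M_i)$ is generated by $\pi_1(F)$ and $t_i$, the arc $t_i$ is not homotopic into $F$.

Let $N(t_i)$ be a thin neighbourhood of $t_i$ in $M_i$, and let $E_i$ be the closure of $M_i\setminus N(t_i)$. Then
$$V=E_1\cup N(t_2),\qquad W=E_2\cup N(t_1)$$
is a genus $g$ Heegaard splitting of $M$. The meridian $a$ of $t_2$ is a $V$-curve, and the meridian $b$ of $t_1$ is a $W$-curve. They are disjoint, and compressing $\Sigma$ along both gives back $F$. Let $G$ be the Goeritz group of this splitting.

\begin{lemma}\label{lem:fixed}
Every element of $G$ fixes the isotopy classes of $a$ and $b$.
\end{lemma}

\begin{proof}
We first check that $\partial E_1\setminus b$ is incompressible in $E_1$. The boundary of a compressing disc can be pushed into $F$. As $F$ is incompressible and $M_1$ is irreducible, the disc cuts off a ball from $M_1$, and this ball contains an end of $t_1$. The disc misses $t_1$, so the ball contains all of $t_1$. Then $t_1$ is homotopic into $F$, which is false.

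Now $V$ is $E_1$ with one $1$-handle attached, whose meridian is $a$. By the usual outermost arc argument, any other $V$-curve disjoint from $b$ is a band sum of the two sides of $a$. Such a curve bounds a one-holed torus containing $a$. In the same way, a $W$-curve disjoint from $a$ is either $b$ or the boundary of a one-holed torus containing $b$.

Let $\mathcal C_0$ consist of the $V$-curves disjoint from $b$ and the $W$-curves disjoint from $a$. We claim that a $W$-curve $w$ disjoint from a $V$-curve $c\in\mathcal C_0$ also lies in $\mathcal C_0$. This is clear unless $c$ bounds a one-holed torus containing $a$, and $w$ is a non-separating curve in this torus. In that case $c$ is itself a $W$-curve disjoint from $a$, so it bounds a one-holed torus containing $b$. Since $g>2$, the two tori coincide. Then $a$ and $b$ are parallel, which is false. This proves the claim, and the same holds with $V$ and $W$ exchanged.

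If there were a disjoint pair of a $V$-curve and a $W$-curve outside $\mathcal C_0$, then $\Sigma$ would be critical. By Theorem \ref{thm:barrier}, the closed incompressible surface $F$ could then be isotoped into a handlebody, which is impossible. So every such pair lies in $\mathcal C_0$, and $(a,b)$ is the only one in which both curves are non-separating.
\end{proof}

\subsection{An infinitely generated quotient}

\begin{proof}[Proof of Theorem \ref{thm:closed}]
By Lemma \ref{lem:fixed}, a finite-index subgroup of $G$ preserves each side of $a$ and of $b$. An element of this subgroup induces a mapping class of $F$ fixing the four endpoints of $t_1$ and $t_2$. It also induces a homeomorphism of each pair $(M_i,t_i)$, with this behaviour on the boundary.

The mapping class group of $M_1$ is finite. So the elements that become trivial in the mapping class group of $F$, once the four points are forgotten, form a finite-index subgroup $G_1\leq G$. Choose an endpoint $p$ of $t_1$ and an endpoint $q$ of $t_2$, and forget the other two. The Birman exact sequence gives a homomorphism
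$$\rho\colon G_1\longrightarrow P_2(F)$$
to the pure braid group of $F$ based at $(p,q)$. Let $K$ be the kernel of the map $P_2(F)\to\pi_1(F,p)\times\pi_1(F,q)$ that records the two strands separately. We claim that $\rho(G_1)=K$.

Take an element of $G_1$, and let $h$ be the induced homeomorphism of $(M_1,t_1)$. Isotope $h$ to a homeomorphism $h'$ that is the identity on $F$. During the isotopy the ends of $t_1$ trace out loops $\gamma_1,\gamma_2$ in $F$, and $h'(t_1)$ is homotopic to $\gamma_1^{-1}t_1\gamma_2$ relative to its ends.

By Mostow rigidity, $h'$ acts on $\pi_1(M_1,p)$ as conjugation by an orientation-preserving isometry of $\mathbb H^3$. This isometry centralises the Fuchsian group $\pi_1(F,p)$, so it is trivial. Hence $h'(t_1)$ is also homotopic to $t_1$, and $\gamma_1\simeq t_1\gamma_2t_1^{-1}$. As $\pi_1(F)$ is malnormal and $t_1$ is not homotopic into $F$, both loops are null-homotopic. The same argument applies to $t_2$. Thus $\rho(G_1)\subset K$.

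The group $K$ is the kernel of $\pi_1(F\setminus\{q\},p)\to\pi_1(F,p)$. It is the normal closure of a small loop around $q$, which as a mapping class is the twist about the boundary of a neighbourhood of an embedded arc from $p$ to $q$. Every conjugate of this twist is a twist of the same form, so these twists generate $K$. Given such an arc, move it off the two forgotten endpoints. It becomes an arc in $\Sigma$ from $b$ to $a$. The eyeglass twist along it lies in $G_1$, by Section \ref{sec:eyeglass}, and $\rho$ sends it to the given generator. This proves the claim.

Finally, $K$ is the fundamental group of the universal cover of $F$ with all the lifts of $q$ removed. This is a plane with infinitely many punctures, so $K$ is free of infinite rank. Hence neither $G_1$ nor $G$ is finitely generated.
\end{proof}

\end{document}
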